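\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\ext}{{\rm ext}}
\def\div{{\rm div}\,}

\title[The Euler equations outside free point obstacles]{The two dimensional Euler equations\\ outside free point obstacles:\\ uniqueness for the vortex-wave system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
G\'erard-Varet and Lacave \cite{GVL2} solved the two dimensional Euler equations outside finitely many obstacles of arbitrary shape, with the exception of points. A point obstacle which carries a circulation and moves freely with the fluid is a point vortex, and the equations then become the vortex-wave system of Marchioro and Pulvirenti. Existing uniqueness results for this system require the vorticity to be flat near the vortices. We prove uniqueness for every initial vorticity in $L^1\cap L^\infty$, and for any number of vortices of any signs, as long as they do not collide. We also obtain a H\"older stability estimate.
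\end{abstract}
\maketitle

\section{Introduction}

Consider an ideal incompressible fluid in the plane, whose vorticity is the sum of a bounded function $\omega$ and of $n$ point vortices $\gamma_i\delta_{z_i(t)}$, with $\gamma_i\neq0$. Set $G(x)=\frac1{2\pi}\ln|x|$ and $K=\na^\perp G$, where $\na^\perp=(-\pa_2,\pa_1)$. The Euler equations take the form of the \emph{vortex-wave system}:
\begin{gather}
\pa_t\omega+\div(u\omega)=0,\qquad u=v+\sum_{j=1}^n\gamma_jK(\cdot-z_j),\label{VW1}\\
\dot z_i=v(t,z_i)+\sum_{j\neq i}\gamma_jK(z_i-z_j),\label{VW2}\\
v=K*\omega.\label{VW3}
\end{gather}
For $n=0$, Yudovich's theorem \cite{Yudo} gives a unique solution for each $\omega^0\in L^1\cap L^\infty$.

\medskip
When singular obstacles are put in the fluid, existence is well understood. G\'erard-Varet and Lacave \cite{GVL1,GVL2} obtained global weak solutions outside any finite family of disjoint connected compact sets, provided none of them is a point. Points have zero capacity, and the fluid feels them only through their circulation. A shrinking obstacle leaves behind a fixed point vortex if it is held in place \cite{ILL}. If it is light and free to move, the limit is \eqref{VW1}-\eqref{VW3}, see \cite{GLS}.

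Uniqueness is a different matter. As pointed out in \cite[Rem. 1.3]{GVL2}, the usual arguments need a velocity which is nearly Lipschitz. Agrawal and Nahmod \cite{AN} went beyond this for a class of boundaries below $C^{1,1}$. Near a point vortex, however, $\na u$ is of size $|x-z_i|^{-2}$ and is not even integrable.

\medskip
The system \eqref{VW1}-\eqref{VW3} was introduced in 1991 by Marchioro and Pulvirenti \cite{MP}. They proved global existence for $\omega^0\in L^1\cap L^\infty$ when the $\gamma_i$ have the same sign, and left uniqueness open. Starovoitov \cite{Star} proved uniqueness for Lipschitz vorticities under a flatness condition at the vortex. The closest result to ours is due to Lacave and Miot \cite{LM}, who treated bounded vorticities that are \emph{constant in a neighbourhood of the vortex}. This property is propagated by the flow, so that the singular part of the velocity never acts on a vorticity gradient. The introduction of \cite{LZ} discusses this restriction, and its counterpart in domains with corners. To our knowledge, uniqueness without a flatness condition has remained open, even for one vortex and $\omega^0\in C^\infty_c(\R^2)$.

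\medskip
{\it The purpose of this paper is to show that no condition is needed: Yudovich's theorem holds in the presence of point vortices.}

\medskip
By a \emph{weak solution} on $[0,\bar T]$ with data $(\omega^0,z^0_1,\dots,z^0_n)$ we mean a function
$$\omega\in L^\infty(0,\bar T;L^1\cap L^\infty(\R^2))$$
together with Lipschitz curves $z_i$ issued from $z_i^0$, with $z_i(t)\ne z_j(t)$ for $i\neq j$. We ask that \eqref{VW2} holds for almost every $t$, and that \eqref{VW1} holds in the sense of distributions with initial value $\omega^0$.

\begin{theorem}\label{main}
Let $\gamma_1,\dots,\gamma_n$ be nonzero real numbers, let $z_1^0,\dots,z_n^0$ be distinct points, and let $\omega^0\in L^1\cap L^\infty(\R^2)$. For any $\bar T>0$, the system \eqref{VW1}-\eqref{VW3} has at most one weak solution on $[0,\bar T]$ with these data.
\end{theorem}

Together with \cite{MP}, this gives exactly one global solution when the circulations have the same sign, and in particular for a single vortex.

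\medskip
The point obstacles may coexist with the obstacles of \cite{GVL2}. Let $\Omega=\R^2\setminus\bigcup_{l=1}^k\mathcal C^l$ be connected, where the $\mathcal C^l$ are disjoint connected compact sets not reduced to points. Once the circulations around the $\mathcal C^l$ are prescribed, the law \eqref{VW3} is replaced by
\begin{equation}\label{BS}
v=K*\omega+\na^\perp\Big(h+\int H(\cdot,y)\,\omega(y)\,dy+\sum_{j=1}^n\gamma_jH(\cdot,z_j)\Big).
\end{equation}
Here $h$ is harmonic in $\Omega$, and $H$ is the regular part of the hydrodynamic Green function. It is smooth and symmetric on $\Omega\times\Omega$ (see \cite{Lin}; the case of rough obstacles reduces to that of disks by a conformal map).

\begin{theorem}\label{main2}
For given data, the system \eqref{VW1}, \eqref{VW2}, \eqref{BS} has at most one weak solution on $[0,\bar T]$ whose vortices and support of vorticity stay in a compact subset of $\Omega$.
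\end{theorem}

\begin{remark}
The space $L^\infty$ cannot be replaced by $\bigcap_{p<\infty}L^p$, even for $n=0$: see the recent counterexamples of Choi \cite{Choi} and Coiculescu \cite{Coi}.
\end{remark}

\begin{remark}
The proof uses that $v-\dot z_i$, corrected by the field of the other vortices, vanishes at $z_i$. It does not cover the fixed vortex of \cite{ILL}, and we claim nothing in that case.
\end{remark}

We now describe the proof. We remove the vorticity within a distance $\eps$ of the vortices and smooth the kernel at scale $\eps^4$. The task is to show that perturbations of this approximate system grow at most like $e^{CLt}$, with $L=\ln\frac1\eps$, as they do without vortices. In polar coordinates around a vortex with $\gamma_i=2\pi$, the angular displacement $\alpha$ of a particle roughly satisfies
$$\ddot\alpha=2r^{-4}\psi_{\theta\theta}\,\alpha+\text{nonlocal terms},$$
where $\psi$ is the regular part of the stream function. The potential $r^{-4}\psi_{\theta\theta}$ can be as large as $Lr^{-2}$. We show that it is nevertheless the time derivative of a function of size $L$ in mean square.

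The reason is that particles overtake each other. Two nearby particles with angle difference $\xi(t)$ interact through the finite part of $\xi^{-2}$, whose time integral vanishes if $\xi$ is linear in $t$. This is a Lagrangian form of the Orr mechanism, which also underlies the study \cite{IJ} of small Gevrey perturbations of a point vortex. The difficulty is that $\xi$ is not linear. Each dyadic time scale contributes an error, and adding these errors loses a logarithm that we cannot afford. The main observation is that they telescope, because of a Wronskian identity (Lemma \ref{wronski}). This identity uses only that the flow twists, and the twist follows in turn from the bound on the potential.

\medskip
The paper is organized as follows. Section \ref{sec2} introduces the approximate system and states a stability theorem, which contains Theorems \ref{main} and \ref{main2}. Section \ref{sec3} is the core of the paper: it gives the bound on the potential. In Section \ref{sec4} we estimate the linearized flow and conclude by a duality argument.

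\section{Trajectories and approximation}\label{sec2}

From now on we consider \eqref{VW1}, \eqref{VW2}, \eqref{BS} in the whole plane, with $h\in C_c^\infty(\R^2)$ and a symmetric $H\in C_c^\infty(\R^2\times\R^2)$. Theorem \ref{main} is the case $h=H=0$. In Theorem \ref{main2}, we cut off $h$ and $H$ away from a compact set which contains the two solutions to be compared.

We recall from \cite[Chap. 2]{MPbook} that $K*f$ is log-Lipschitz for $f\in L^1\cap L^\infty$, and that
\begin{equation}\label{Kf}
\|K*f\|_{L^\infty}\le C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}.
\end{equation}
The following fact comes from \cite{MP,LM}. We include the short argument.

\begin{lemma}\label{lagr}
For any weak solution, $u$ has a unique flow $X(t,a)$, defined for $a\notin\{z_1^0,\dots,z_n^0\}$. This flow avoids the vortices and preserves the Lebesgue measure, and $\omega(t,X(t,a))=\omega^0(a)$.
\end{lemma}

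\begin{proof}
Away from the vortices, $u$ is divergence free and log-Lipschitz. Since $K(x)\cdot x=0$, the distance $r=|X-z_i|$ satisfies
\begin{equation}\label{radial}
|\dot r|\le Cr|\ln r|
\end{equation}
when it is small. So trajectories never meet a vortex, forward or backward in time, and they form a measure preserving flow.

The function $f=\omega-\omega^0\circ X^{-1}$ solves the transport equation with zero data. Away from the vortices, $u$ is locally in $L^\infty_tH^1_x$, so $f^2$ solves the same equation there, by DiPerna and Lions \cite{DL}. Test it against a cutoff which vanishes within a distance $\lambda$ of each $z_i$ and is radial around it. The field $K(\cdot-z_i)$ does not contribute, and the error is $O(\lambda^{-1}\lambda^2)$. Letting $\lambda\to0$ gives $f=0$.
\end{proof}

\begin{theorem}\label{stab}
Let $M>0$ and $0<d\le1$. There are positive constants $t_*,\eps_*,C$, depending only on $M,d,h,H$ and the $\gamma_i$, with the following property. Let $(\omega,z)$ and $(\tilde\omega,\tilde z)$ be weak solutions on $[0,\bar T]$, with flows $X$ and $\tilde X$. Assume that $\omega^0$ and $\tilde\omega^0$ have norm at most $M$ in $L^1\cap L^\infty$, that $|z_i^0-z_j^0|\ge d$ for $i\neq j$, and that
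$$\|\omega^0-\tilde\omega^0\|_{L^1}+\sum_i|z_i^0-\tilde z_i^0|\le\eps^2\quad\text{for some }\eps\in(0,\eps_*].$$
Then, for $0\le t\le\min(\bar T,t_*)$,
$$\sum_i|z_i(t)-\tilde z_i(t)|+\int|X(t,a)-\tilde X(t,a)|\,|\omega^0(a)|\,da\le C\eps^{1/9}.$$
\end{theorem}

If the data are equal, we let $\eps\to0$ and obtain uniqueness up to time $t_*$. The norms of $\omega$ are conserved and the vortices remain separated on $[0,\bar T]$, so the argument can be iterated. Hence Theorems \ref{main} and \ref{main2} follow from Theorem \ref{stab}, whose proof fills the rest of the paper. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $M,d,h,H$ and the $\gamma_i$, and $\eps$ is always small.

\subsection{The approximate system}
We set
$$L=\ln\frac1\eps,\qquad\delta=\eps^4,\qquad G_\delta(x)=\frac1{4\pi}\ln(|x|^2+\delta^2),\qquad R_0=\frac d{100}.$$
The kernel $G_\delta$ is that of Krasny \cite{Krasny}. It is the convolution of $G$ with a probability density, and $\|\na G-\na G_\delta\|_{L^1}\lesssim\delta$.

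The \emph{labels} are the vortex indices $1,\dots,n$ and the points of
$$F=\{a\in\R^2:\ |a-z_i^0|\ge\eps\text{ for all }i\}.$$
They carry the finite signed measure $\mu=\omega^0(a)1_F\,da+\sum_i\gamma_i\delta_i$. For two labels we define $\mathcal G_{ab}(x,y)=G_{ab}(x-y)+H(x,y)$, where $G_{ab}=G_\delta$ if $a,b\in F$, where $G_{ii}=0$, and where $G_{ab}=G$ otherwise. The approximate system is
\begin{equation}\label{approx}
\dot X_a=\na^\perp h(X_a)+\int\na_x^\perp\mathcal G_{ab}(X_a,X_b)\,d\mu(b).
\end{equation}
This is a differential equation in the Banach space of families $(X_a)$ such that $X_a-a$ is bounded and measurable on $F$. It is smooth on the open set where each vortex is at a positive distance from all the other particles. We denote its flow by $\Phi_t$. As $\mathcal G_{ab}(x,y)=\mathcal G_{ba}(y,x)$, the system is Hamiltonian. In particular, if $\zeta$ and $\zeta'$ solve its linearization around the same solution, then
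\begin{equation}\label{sympl}
\sigma(\zeta,\zeta')=\int\zeta_a^\perp\cdot\zeta'_a\,d\mu(a)\quad\text{does not depend on time.}
\end{equation}

Fix a small time $t_1>0$. A solution of \eqref{approx} on $[-2t_1,2t_1]$ is called \emph{admissible} if its value at time $0$ is of one of two kinds:
\begin{itemize}
\item the position of the labels, at some time in $[0,t_1]$, in one of the two solutions of Theorem \ref{stab};
\item $X_a=a$ on $F$, with $X_i$ on the segment $[z_i^0,\tilde z_i^0]$.
\end{itemize}
Let $D_i=\{a\in F:|a-z_i^0|<R_0\}$. Particles have bounded speed away from the vortices, and so do the vortices while they are separated. Moreover \eqref{radial} holds for \eqref{approx} as long as $r\ge\delta$. Therefore we can choose $t_1$, independently of $\eps$, so that admissible solutions exist and satisfy:
\begin{itemize}
\item[(A1)] the vortices are at mutual distance at least $d/2$;
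\item[(A2)] if $|a-z_i^0|\ge\lambda$ with $\eps\le\lambda\le R_0$, then $|X_a-X_i|\ge\lambda^2$;
\item[(A3)] $|X_a-X_i|\le2R_0$ on $D_i$, and $|X_a-X_i|\ge R_0/2$ on $F\setminus D_i$;
\item[(A4)] the image of $|\mu|1_F$ by $a\mapsto X_a$ has density at most $M$.
\end{itemize}

\subsection{The linear estimate}
Let $\zeta$ solve the linearization of \eqref{approx} around an admissible solution. For $a\in D_i$, let $(r_a,\theta_a)$ be the polar coordinates of $X_a-X_i$, and write
$$\zeta_a-\zeta_i=r_a(\alpha_ae_\theta+\beta_ae_r).$$
Thus $\alpha_a$ and $\beta_a$ are the variations of $\theta_a$ and $\ln r_a$. We set
$$w_a=r_a^{-1/2}(\alpha_a,\beta_a),\qquad q_a=r_a^{-5/2}\beta_a\qquad(a\in D_i).$$
For all the other labels, including the vortices, we set $w_a=\zeta_a$ and $q_a=0$. We write $\|\cdot\|$ for the norm of $L^2(|\mu|)$, and note that $\|\zeta\|\lesssim\|w\|$.

\begin{proposition}\label{linear}
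For all $t,t'\in[-t_1,t_1]$,
$$\|w(t)\|\le CL\,e^{CL|t-t'|}\big(\|w(t')\|+\|q(t')\|\big).$$
\end{proposition}

\section{Uniform estimates}\label{sec3}

In this section we fix an admissible solution and a vortex $i$, and we take $X_i(t)$ as the origin. To lighten the formulas we suppose that $\gamma_i=2\pi$. The general case reduces to this one by multiplying $\mu$ and $h$ by a constant, which rescales and possibly reverses time.

We use polar coordinates $(r,\theta)$, and $\rho=\ln r$. In the moving frame the stream function is $\ln r+\psi(t,x)$. A \emph{trajectory} is any solution of
\begin{equation}\label{polar}
\dot\theta=r^{-2}(1+\psi_\rho),\qquad\dot\rho=-r^{-2}\psi_\theta,
\end{equation}
whether or not it carries a label. By (A4), we have $|\na^2\psi|\lesssim L$ for $r\le20R_0$. The equation of the vortex gives $|\na\psi(t,0)|\lesssim\delta$. Hence, for $\delta\le r\le20R_0$,
\begin{equation}\label{crude}
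\text{the first and second derivatives of $\psi$ in $(\theta,\rho)$ are }O(Lr^2).
\end{equation}

We set $T_0=c_0/L$, where the small constant $c_0$ will be fixed later. The letter $J$ denotes a time interval of length $T\le T_0$, and $3J$, $7J$ are the concentric intervals of lengths $3T$, $7T$. For a trajectory, $R$ denotes the value of $r$ at the centre of $J$. Since $|\dot\rho|\lesssim L$, we have $r=R(1+O(c_0))$ on $7J$. A label $b\in D_i$ is a \emph{neighbour} of the trajectory if $R/4\le R_b\le4R$, and is \emph{distant} otherwise.

On $H^1(J)$ we use the algebra norm
$$|g|_J=\|g\|_{L^\infty(J)}+T^{1/2}\|\dot g\|_{L^2(J)}.$$
Note that $|(r/R)^s|_J\lesssim1$ for fixed $s$. For a family $g=(g_a)$, we set $\|g\|_J^2=\int|g_a|_J^2\,d|\mu|(a)$.

\subsection{Decomposition of the stream function}
With $x_b=X_b-X_i$, we write
$$\psi(t,x)=\int_{D_i}\Gamma(x,x_b)\,d\mu(b)+\psi^\ext(t,x),\qquad\Gamma(x,x')=G_\delta(x-x')-G_\delta(x')+x\cdot\na G(x').$$
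The last term of $\Gamma$ accounts for the motion of the frame. The function $\Gamma$ depends only on $\rho$, $\rho'$ and $\theta'-\theta$. By Taylor's formula, for $r,r'\geq\delta$, its first and second derivatives in these variables are
\begin{equation}\label{far}
O\big(r^2N(r,r')\big),\qquad N(r,r')=\frac1{r'\max(r,r')},\qquad\text{if }\frac{r'}r\notin\Big[\frac13,3\Big].
\end{equation}
Its second derivatives are
\begin{equation}\label{near}
O\big(r^2(|x-x'|+\delta)^{-2}\big)\qquad\text{if }\frac{r'}r\in\Big[\frac15,5\Big].
\end{equation}

The term $\psi^\ext$ gathers the contributions of $h$, of $H$, and of the labels outside $D_i\cup\{i\}$. It has the form
\begin{equation}\label{extform}
\psi^\ext(t,x)=\Psi_0(x,X_i)+\int\Psi_b(x,X_i,X_b)\,d\mu(b).
\end{equation}
By (A1) and (A3), the functions $\Psi$ are uniformly smooth for $r\le R_0/4$. We normalize them to vanish at $x=0$. Their $x$-gradient at $0$ is zero, up to a smooth term of size $\delta^2$ due to $G_\delta-G$. So for $\delta\le r\le R_0/4$, their derivatives in $\theta,\rho,X_i,X_b$ are $O(r^2)$. Moreover $\int|\dot X_b|\,d|\mu|\lesssim1$ by (A4). Hence the $(\theta,\rho)$-derivatives of $\psi^\ext$ and of $\pa_t\psi^\ext$ are $O(r^2)$.

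\medskip
The aim of this section is the following estimate.

\begin{proposition}\label{key}
There is a constant $A$ such that, if $c_0$ is small enough, the following holds for all $J\subset[-t_1,t_1]$ of length at most $T_0$.
\begin{itemize}
\item[i)] Along any trajectory with $\eps^3\le R\le4R_0$,
\begin{equation}\label{K1}
\Big|\int_Jr^{-4}\psi_{\theta\theta}\,g\,dt\Big|\le AL\,|g|_J\qquad\text{for all }g\in H^1_0(J).
\end{equation}
\item[ii)] For all families $g_a\in H_0^1(J)$ and $f_b\in H^1(J)$,
$$\iint\Big|\int_Jr_a^{-4}\,\Gamma_{\theta\theta}(x_a,x_b)\,g_af_b\,dt\Big|\,d|\mu|(a)\,d|\mu|(b)\lesssim L\|g\|_J\|f\|_J,$$
where the integral is over the pairs of neighbours in $D_i$.
\end{itemize}
\end{proposition}

If $R^2\ge10^{-3}T$, then \eqref{K1} follows directly from \eqref{crude}. The corresponding part of ii) follows from \eqref{near} and Schur's test. The problem is thus to treat particles which make many turns around the vortex during $J$.

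\subsection{Distant part}

\begin{lemma}\label{distant}
Consider a trajectory with $\eps^3\le R\le R_0/5$, a function $g\in H_0^1(J)$ and a distant label $b$. For $\Xi=\Gamma_{\theta'}$ or $\Xi=\Gamma_{\rho'}$,
$$\Big|\int_Jr^{-4}\,\Xi_\theta(x,x_b)\,g\,dt\Big|\lesssim N(R,R_b)\,|g|_J,\qquad\Big|\int_Jr^{-4}\psi^\ext_{\theta\theta}\,g\,dt\Big|\lesssim|g|_J.$$
\end{lemma}

\begin{proof}
By \eqref{polar}, \eqref{crude} and \eqref{far},
$$\frac d{dt}\Xi(x,x_b)=(r^{-2}-r_b^{-2})\,\Xi_\theta+O(Lr^2N),\qquad\frac d{dt}\psi^\ext_\theta=r^{-2}\psi^\ext_{\theta\theta}+O(Lr^2).$$
We have $|r^{-2}-r_b^{-2}|\gtrsim r^{-2}$, and the logarithmic derivative of this factor is $O(L)$. It remains to integrate by parts in time and to use $LT\le1$.
\end{proof}

Since $\Gamma_{\theta\theta}=-\Gamma_{\theta\theta'}$ and $\int_{D_i}N(R,R_b)\,d|\mu|(b)\lesssim L$, these terms contribute $O(L|g|_J)$ to \eqref{K1}.

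\subsection{The twist property}
Let $I=r^2/2$, so that the flow preserves $d\theta\,dI$. Along a trajectory, we define
$$\cA(t,t')=\frac{\pa\theta(t)}{\pa I(t')},$$
where the derivative is taken at fixed $\theta(t')$. For $\psi=0$ it equals $-2r^{-4}(t-t')$.

\begin{lemma}\label{twist}
Assume that a trajectory satisfies \eqref{K1} on the interval with endpoints $t'$ and $t$, with a constant $A'\ge1$ in place of $A$. If $A'L(|t-t'|+r(t')^2)$ is small enough, then
\begin{equation}\label{tw}
\Big|\frac{\cA(t,t')}{-2r(t')^{-4}(t-t')}-1\Big|\le B\big(|t-t'|+r(t')^2\big)
\end{equation}
with $B=CA'L$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the variation of $\theta$, and let $p$ be the variation of $I$ multiplied by $-2r^{-4}$. Since $\dot I=-\psi_\theta$, \eqref{crude} gives
$$\dot\alpha=(1+O(Lr^2))\,p+O(L)\,\alpha,\qquad\dot p=2r^{-4}\psi_{\theta\theta}\,\alpha+O(L)\,p.$$
Let $W$ be the primitive of $2r^{-4}\psi_{\theta\theta}$ which has mean zero on the interval. Taking $\dot g=W$ in \eqref{K1}, we find $\int W^2\lesssim(A'L)^2|t-t'|$. We now use the quasi-derivative $\tilde p=p-W\alpha$, as is customary for Sturm-Liouville equations with distributional potentials \cite{SS}. With $V=L+|W|$,
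$$\dot\alpha=(1+O(Lr^2))\,\tilde p+O(V)\,\alpha,\qquad\dot{\tilde p}=O(V)\,\tilde p+O(V^2)\,\alpha.$$
We start from $\alpha(t')=0$, so that $\tilde p(t')=p(t')$. Both $\int V$ and $|t-t'|\int V^2$ are $O(A'L|t-t'|)$, which is small. Hence $\sup|\alpha|\lesssim|t-t'|\sup|\tilde p|$, and then $\tilde p=p(t')(1+O(A'L|t-t'|))$. Integrating the first equation yields \eqref{tw}.
\end{proof}

\subsection{Neighbouring part}\label{secnear}
We fix $J$ and a trajectory $a$ with $R^2\le10^{-3}T$. By (A2), it has no neighbour unless $R\ge\eps^2/4$, which we assume. In this subsection we work under the hypothesis
\begin{equation}\label{hyp}
\begin{gathered}
\text{all trajectories with radius in $[R/20,20R]$ satisfy \eqref{tw} for $t,t'\in7J$,}\\
\text{with a constant $B$ such that }L\le B\le\frac1{100\,T}.
\end{gathered}
\end{equation}
\emph{The implicit constants below do not depend on $B$.}

\subsubsection{Crossings}
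Consider two trajectories with radii in $[R/5,5R]$, and mark the second one with primes. Let $y=\rho'-\rho$, and let $\xi$ be a continuous determination of $\theta'-\theta$. By \eqref{crude},
\begin{equation}\label{rel}
|\dot\xi-(r'^{-2}-r^{-2})|+|\dot y|\lesssim L(|\xi|+|y|).
\end{equation}
We say that there is a \emph{crossing} at $t_0\in3J$ if $\xi(t_0)=0$ and $y_0:=y(t_0)\neq0$. We then set
$$\eta=r'(t_0)^{-2}-r(t_0)^{-2},\qquad\text{so that }|\eta|\sim R^{-2}|y_0|.$$
At time $t_0$, the two particles are joined by a radial segment. We index the trajectories issued from this segment by their action $I$ at time $t_0$. By \eqref{hyp},
$$\cA_I(t_0+s,t_0)=m^0_I\,s\,(1+e_I(s)),\qquad m_I^0=-2r_I(t_0)^{-4},\qquad|e_I(s)|\lesssim B(|s|+R^2),$$
and $|e_I|\le1/10$. Now $\xi(t)=\int\cA_I(t,t_0)\,dI$ and $\eta=\int m^0_I\,dI$. Denoting by $\langle\cdot\rangle$ the average for the probability measure $m_I^0\,dI/\eta$, we obtain
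\begin{equation}\label{cross}
\xi(t_0+s)=\eta s\,\big(1+\langle e_I(s)\rangle\big)\qquad\text{for }t_0+s\in7J.
\end{equation}
In particular $\xi$ changes sign at $t_0$, and vanishes nowhere else in $7J$.

The next lemma is the cancellation on which the paper rests. Estimating its integrand in absolute value would lose a factor $\ln(\tau_2/\tau_1)$. We set $\varrho(s)=r(t_0)^4/r(t_0+s)^4$.

\begin{lemma}\label{wronski}
If $R^2\lesssim\tau_1\le\tau_2\le\min(2T,6/|\eta|)$, then
$$\Big|\int_{\tau_1\le|s|\le\tau_2}\Big(\frac{\varrho(s)\,\eta^2}{\xi(t_0+s)^2}-\frac1{s^2}\Big)ds\Big|\lesssim B.$$
\end{lemma}

\begin{proof}
Fix one of the intermediate trajectories and drop the index $I$. Let $\alpha_1(t)=\cA(t,t_0)$ and $\alpha_2(t)=\pa\theta(t)/\pa\theta(t_0)$. Let $m=\pa_I\dot\theta=-2r^{-4}(1+O(Lr^2))$. The linearized flow in the variables $(\theta,I)$ has determinant one. This gives the two identities
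$$\frac d{dt}\frac{\alpha_2}{\alpha_1}=-\frac m{\alpha_1^2},\qquad\cA(t,t')=\alpha_1(t)\alpha_2(t')-\alpha_2(t)\alpha_1(t').$$
By the second one and \eqref{hyp}, for $\tau_1\le\tau\le\tau_2$,
$$Q(\tau):=\frac{\alpha_2}{\alpha_1}(t_0+\tau)-\frac{\alpha_2}{\alpha_1}(t_0-\tau)=-\frac{\cA(t_0+\tau,t_0-\tau)}{\cA(t_0+\tau,t_0)\,\cA(t_0-\tau,t_0)}=\frac1{m^0}\Big(\frac2\tau+O(B)\Big).$$
In what follows, integrals are over $\tau_1\le|s|\le\tau_2$. By the first identity,
$$\int\frac{m/m^0}{s^2(1+e)^2}\,ds=m^0\big(Q(\tau_1)-Q(\tau_2)\big)=\int\frac{ds}{s^2}+O(B).$$

We restore the index $I$. By \eqref{rel}, \eqref{cross} and Gronwall's lemma, $\rho_I-\rho$ varies by $O(L|\eta|s^2)$ between $t_0$ and $t_0+s$. Hence $m_I/m_I^0=\varrho+O(LR^2+L|\eta|s^2)$. Replacing $m_I/m_I^0$ by $\varrho$ thus costs $O(LR^2/\tau_1+L|\eta|\tau_2)=O(L)$. Finally we average over $I$. We have
$$\big\langle(1+e_I)^{-2}\big\rangle=(1+\langle e_I\rangle)^{-2}+O(B^2s^2),$$
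and the last term costs $O(B^2T)=O(B)$. We conclude by \eqref{cross}.
\end{proof}

\subsubsection{The kernel}
For a neighbour, we define $Y>0$ by $\cosh Y=\cosh y+\delta^2/(2rr')$. Then
\begin{equation}\label{Y}
Y\sim|y|+\delta/R,\qquad|\dot Y|\lesssim L(|\xi|+Y).
\end{equation}
Up to a function independent of $\xi$, the kernel $\Gamma$ equals
$$\Gamma_0(\xi,Y,y)=\frac1{4\pi}\ln(\cosh Y-\cos\xi)+\frac{e^{-y}}{2\pi}\cos\xi.$$
As $\cosh Y-\cos\xi=2|\sin\frac{\xi+\sqrt{-1}\,Y}2|^2$, the function $\Gamma_0-\frac1{4\pi}\ln(\xi^2+Y^2)$ is smooth for $|\xi|\le5$.

Let $\chi$ be smooth, supported in $[-5,5]$, equal to $1$ on $[-1,1]$, and such that its $2\pi$-translates add up to $1$. We set $\kappa=\pa_\xi^2(\chi(\xi)\Gamma_0)$. Then $\Gamma_{\theta\theta}$ is the sum of $\kappa(\xi,Y,y)$ over all determinations of $\xi$. Moreover,
\begin{equation}\label{kappa}
|\kappa|\lesssim(|\xi|+Y)^{-2},\qquad|\na\kappa|\lesssim(|\xi|+Y)^{-3},
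\end{equation}
and for $|\xi|\ge Y/2$,
\begin{equation}\label{kappa1}
\kappa=-\frac1{2\pi\xi^2}+\kappa_1,\qquad|\kappa_1|\lesssim1+\frac{Y^2}{\xi^4},\qquad|\na\kappa_1|\lesssim1+\frac Y{\xi^4}.
\end{equation}

We call \emph{encounter} a neighbour $b$ together with a determination $\xi$ such that $\min_J|\xi|\le5$. Encounters are measured by $|\mu|$, counted with multiplicity. An encounter is \emph{fast} if it has a crossing $t_0\in3J$ with $|\eta|T\ge\delta/R$. Otherwise it is \emph{slow}.

We will use the maximal operator
$$\cM f(t)=\sup_{0<s_1<s_2}\Big|\int_{s_1<|s|<s_2}f(t+s)\frac{ds}s\Big|+\sup_{s_1>0}\frac1{s_1}\int_{|s|<s_1}|f(t+s)|\,ds,$$
which is bounded on $L^2(\R)$, see \cite[Chap. I and II]{Stein}. Functions in $H^1(J)$ are extended by constants outside $J$.

\begin{lemma}\label{fast}
For a fast encounter and $g\in H_0^1(J)$,
$$\Big|\int_Jr^{-4}\kappa(\xi,Y,y)\,g\,dt\Big|\lesssim\frac1{R^4\eta^2}\Big(\cM\dot g(t_0)+\frac{\|g\|_{L^\infty}}T\Big).$$
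\end{lemma}

\begin{proof}
Let $Y_0=Y(t_0)$, $\tau=Y_0/|\eta|$ and $\tau_2=\min(2T,6/|\eta|)$. We have $\tau\gtrsim R^2$ and $\tau\le5/|\eta|$. We compare
$$P(s)=\eta^2\varrho(s)\,\kappa(\xi,Y,y)|_{t_0+s}\qquad\text{and}\qquad P_0(s)=\eta^2\kappa(\eta s,Y_0,y_0).$$
We must bound $\int P(s)g(t_0+s)\,ds$. Only the range $|s|\le\tau_2$ contributes, both for $P$ and for $P_0$.

The function $P_0$ has a primitive which vanishes for $|s|\ge5/|\eta|$, and which equals
$$\frac1{2\pi}\frac s{s^2+\tau^2}+O(|\eta|)$$
elsewhere. The difference between $s/(s^2+\tau^2)$ and $s^{-1}1_{|s|>\tau}$ is $O(\tau/(s^2+\tau^2))$. An integration by parts therefore gives $|\int P_0\,g|\lesssim\cM\dot g(t_0)$.

Next, by \eqref{rel}, \eqref{cross}, \eqref{Y} and Gronwall's lemma,
\begin{equation}\label{dev}
|\xi-\eta s|+|Y-Y_0|+|y-y_0|\lesssim B|\eta s|(|s|+\tau),\qquad|\varrho-1|\lesssim L|s|.
\end{equation}
In addition, $|\xi-\eta s|\le|\eta s|/10$, and $|Y-Y_0|\le(|\eta s|+Y_0)/10$ since $c_0$ is small. So \eqref{kappa} yields $|P-P_0|\lesssim B/(|s|+\tau)$. As $|g(t_0+s)-g(t_0)|\le|s|\,\cM\dot g(t_0)$,
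$$\Big|\int_{|s|\le\tau_2}(P-P_0)\,\big(g(t_0+s)-g(t_0)\big)\,ds\Big|\lesssim BT\,\cM\dot g(t_0).$$

Since $B\le1/T$, it remains to show that $\int_{|s|\le\tau_2}(P-P_0)=O(B)$. This is clear for the part where $|s|\le\tau$. For $\tau\le|s|\le\tau_2$ we use \eqref{kappa1}. The term $-1/(2\pi\xi^2)$ contributes $O(B)$ by Lemma \ref{wronski}. In this range $Y\lesssim|\eta|(\tau+Ls^2)$ and $|\eta s|\le6$. So by \eqref{dev}, the contribution of $\kappa_1$ to $P-P_0$ is $O\big(B(\tau s^{-2}+L+|\eta|)\big)$. Its integral is $O(B)$ as well.
\end{proof}

\subsubsection{Counting the encounters}
For an encounter, we set $\ell=\delta/R+\max_J|\xi|$.

\begin{lemma}\label{count}\
\begin{itemize}
\item[a)] A slow encounter satisfies $\ell\lesssim1$ and $|\kappa|\lesssim\ell^{-2}$ on $J$.
\item[b)] The integral of $R^{-4}T\ell^{-2}$ over the encounters with $\ell\lesssim1$ is $O(L)$.
\item[c)] On fast encounters, the image of the measure $R^{-4}\eta^{-2}d|\mu|$ by the crossing time is at most $CL\,dt_0$.
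\end{itemize}
\end{lemma}

\begin{proof}
a) If there is a crossing, then $\ell\lesssim\delta/R\lesssim Y$ by \eqref{cross}. The same holds if the two trajectories coincide and $\xi=0$. Otherwise $\xi$ has a sign on $3J$, say $\xi>0$, and it suffices to prove that $\max_J\xi\le3\min_J\xi$.

Let $t'\in J$ be a point where the minimum is reached, and let $t''\in J$. Let $t_-$ be the endpoint of $3J$ such that $t'$ lies between $t_-$ and $t''$. Consider the trajectories which cross $a$ at time $t_-$, with radius in $[R/2,2R]$. As $|t'-t_-|\ge T\ge10^3R^2$, \eqref{cross} and the intermediate value theorem provide one of them, say $c$, such that $(\theta_c-\theta_a)(t')=\xi(t')$. By \eqref{cross} again, $(\theta_c-\theta_a)(t'')\le3\xi(t')$. Now $b$ crosses $c$ at time $t'$, and $\theta_b-\theta_c>0$ at $t_-$. Hence $\theta_b-\theta_c\le0$ at $t''$, and $\xi(t'')\le3\xi(t')$.

b) Consider the encounters with $\ell\le\lambda$, at the initial time of $J$. They lie in $|\xi|\le\lambda$. Two of them with the same value of $\xi$ cross each other at that time, and their angles differ by at most $2\lambda$ at the end of $J$. By \eqref{cross}, their values of $\rho$ differ by $O(R^2\lambda/T)$. The area element is $r^2d\rho\,d\theta$, so by (A4) these encounters have measure $O(R^4\lambda^2/T)$. Each dyadic value of $\ell$ thus contributes $O(1)$, and there are $O(L)$ such values.

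c) The flow preserves area. So by (A4), the measure of the encounters with $(t_0,y_0)$ in a set $E$ is bounded by the flux through the moving ray $\xi=0$, namely by
$$M\int_Er'^2|\dot\xi|\,dy_0\,dt_0\lesssim\int_E|y_0|\,dy_0\,dt_0.$$
Here we used \eqref{rel} and $LR^2\le1$. Therefore $R^{-4}\eta^{-2}d|\mu|\lesssim dt_0\,dy_0/|y_0|$. Fast encounters satisfy $\delta^2\le|y_0|\le2$, and the result follows.
\end{proof}

We can now add up the encounters. The slow ones are handled by a) and b), and the fast ones by Lemma \ref{fast} and c). Since $\int_{3J}\cM\dot g\lesssim T^{1/2}\|\dot g\|_{L^2}$, we obtain, under the hypothesis \eqref{hyp},
\begin{equation}\label{nearsum}
\int_{\rm neighbours}\Big|\int_Jr^{-4}\,\Gamma_{\theta\theta}(x,x_b)\,g\,dt\Big|\,d|\mu|(b)\lesssim L|g|_J.
\end{equation}

\subsection{Proof of Proposition \ref{key}}
We choose $A\geq1$ larger than the constant of the easy case $R^2\ge10^{-3}T$, and larger than the sum of the constants given by Lemma \ref{distant} and \eqref{nearsum}. This choice depends neither on $B$ nor on $c_0$.

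We argue by induction on the length of the interval. Let $(\mathrm P_S)$ be the assertion that i) holds for all intervals of length at most $S$ contained in $[-2t_1+10S,2t_1-10S]$. For $S\le\eps^6$, only the easy case occurs, so $(\mathrm P_S)$ is true.

Assume $(\mathrm P_S)$ with $2S\le T_0$. Take an interval $J$ and a trajectory as in $(\mathrm P_{2S})$. By the choice of $A$, it is enough to check \eqref{hyp} when $R^2\le10^{-3}T$ and $R\ge\eps^2/4$. The interval $7J$ lies in the time range of $(\mathrm P_S)$, and $[R/20,20R]$ lies well inside its range of radii. A function of $H_0^1(J')$, with $J'\subset7J$, splits by a partition of unity into a bounded number of functions supported in intervals of length at most $S$. Hence \eqref{K1} holds on all such $J'$ with the constant $CA$. By Lemma \ref{twist}, \eqref{tw} holds with $B=C'AL$. Then $BT\le C'Ac_0\le1/100$ if $c_0$ is small enough. This proves $(\mathrm P_{2S})$, and by induction i).

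\medskip
We turn to ii), for the pairs with $R_a^2\le10^{-3}T$. The twist property is now known for all the trajectories involved. The proofs of b) and c) in Lemma \ref{count} therefore apply also when $b$ is fixed and $a$ varies. Slow encounters are then handled by a), b) and Schur's test.

For a fast encounter, we apply Lemma \ref{fast} to $g_af_b$. Writing $f=f(t_0)+(f-f(t_0))$ and using Hardy's inequality, we have
$$\cM(f\dot g)(t_0)\lesssim\|f\|_{L^\infty}\,\cM\dot g(t_0)+\|\dot f\|_{L^2}\|\dot g\|_{L^2},$$
and similarly for $g\dot f$. So the fast encounters contribute at most a constant times
$$\int\Big(|f_b|_J\,\cM\dot g_a(t_0)+|g_a|_J\,\cM\dot f_b(t_0)+\frac{|f_b|_J|g_a|_J}T\Big)d\nu,\qquad d\nu=\frac{d|\mu|(a)\,d|\mu|(b)}{R_a^4\,\eta^2}.$$
By c), the images of $\nu$ by $(a,t_0)$ and by $(b,t_0)$ are both at most $CL\,d|\mu|\,dt_0$, with $t_0\in3J$. Thus
$$\int|f_b|_J^2\,d\nu\lesssim LT\|f\|_J^2,\qquad\int\big(\cM\dot g_a(t_0)\big)^2d\nu\lesssim\frac LT\|g\|_J^2,$$
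and the same holds with $f$ and $g$ exchanged. The Cauchy-Schwarz inequality ends the proof. \qed

\section{Stability}\label{sec4}

\subsection{The linearized equations}
We return to the quantities $w$ and $q$ of Proposition \ref{linear}. The first is controlled pointwise in time, and the second only weakly.

\begin{lemma}\label{lineq}
On $[-t_1,t_1]$, we have
\begin{equation}\label{L1}
\|\dot w\|\lesssim\|q\|+L\|w\|.
\end{equation}
If $J\subset[-t_1,t_1]$ has length at most $T_0$, then for any family $g_a\in H_0^1(J)$,
\begin{equation}\label{L2}
\Big|\int_J\int\dot q_a\,g_a\,d|\mu|(a)\,dt\Big|\lesssim L\Big(\|w\|_J+\int_J\|q\|\,dt\Big)\|g\|_J.
\end{equation}
\end{lemma}

\begin{proof}
We use three consequences of (A4). First, $r_a^{-1/2}$ is bounded in $L^2(D_i,|\mu|)$. Second, by Schur's test, the kernel $(|X_a-X_b|+\delta)^{-2}$ has norm $O(L)$ on $L^2(F,|\mu|)$. Third, the kernel
\begin{equation}\label{schur}
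\Big(\frac{r_b}{r_a}\Big)^{1/2}N(r_a,r_b)=\frac1{r_ar_b}\min\Big(\frac{r_a}{r_b},\frac{r_b}{r_a}\Big)^{1/2}
\end{equation}
has norm $O(1)$ on $L^2(D_i,|\mu|)$, by Schur's test with the weight $1/r$.

\smallskip
\emph{Proof of \eqref{L1}.} For a vortex,
$$|\dot\zeta_i|\lesssim\|w\|+\int_{D_i}r_b^{-2}|\zeta_b-\zeta_i|\,d|\mu|=\|w\|+\int_{D_i}r_b^{-1/2}|w_b|\,d|\mu|\lesssim\|w\|.$$
For a fluid particle at a distance at least $R_0/8$ from all the vortices,
$$|\dot w_a|\lesssim L|w_a|+L\|w\|+\int_F(|X_a-X_b|+\delta)^{-2}|\zeta_b|\,d|\mu|(b),$$
and the right-hand side has norm $O(L\|w\|)$.

Now let $a\in D_i$ with $r=r_a\le R_0/4$, and normalize $\gamma_i=2\pi$ as before. Linearizing \eqref{polar} gives
\begin{equation}\label{ab}
\begin{aligned}
\dot\alpha_a&=-2r^{-2}\beta_a+O(L)\alpha_a+O(L)\beta_a+r^{-2}\phi_\rho,\\
\dot\beta_a&=-r^{-2}\psi_{\theta\theta}\,\alpha_a+O(L)\beta_a-r^{-2}\phi_\theta,
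\end{aligned}
\end{equation}
where $\phi$ is the variation of $\psi$:
$$\phi=\int_{D_i}(\Gamma_{\theta'}\alpha_b+\Gamma_{\rho'}\beta_b)\,d\mu(b)+\phi^\ext.$$
By \eqref{extform}, the $(\theta,\rho)$-derivatives of $\phi^\ext$ are $O(r^2\|w\|)$. We multiply \eqref{ab} by $r^{-1/2}$. By \eqref{far} and \eqref{near}, the integral terms act on $w_b$ through the two kernels above. This proves \eqref{L1}.

\smallskip
\emph{Proof of \eqref{L2}.} If $R_a\ge R_0/5$, then $|\dot q_a|\lesssim|\dot w_a|+L|w_a|$, and these labels contribute $O(\|w\|_J\|g\|_J)$. For the others, \eqref{ab} gives
$$\dot q_a=O(L)q_a-r^{-9/2}\Big(\psi_{\theta\theta}\,\alpha_a+\int_{D_i}(\Gamma_{\theta\theta'}\alpha_b+\Gamma_{\theta\rho'}\beta_b)\,d\mu(b)+\phi_\theta^\ext\Big).$$
The first term is harmless, and we go through the others in turn.

The term with $\psi_{\theta\theta}$ is bounded by Proposition \ref{key} i), with the test function $r^{-1/2}\alpha_ag_a$.

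For distant $b$, we use Lemma \ref{distant} with the test functions $r_a^{-1/2}g_a\alpha_b$ and $r_a^{-1/2}g_a\beta_b$. This gives the kernel \eqref{schur} times $|g_a|_J|w_b|_J$, hence a total of $O(\|w\|_J\|g\|_J)$.

For neighbours, the term with $\Gamma_{\theta\theta'}=-\Gamma_{\theta\theta}$ is bounded by Proposition \ref{key} ii), because $R_a\sim R_b$. The other one satisfies
$$|r^{-9/2}\Gamma_{\theta\rho'}\beta_b|\lesssim(|X_a-X_b|+\delta)^{-2}|q_b|,$$
and contributes $O(L\|g\|_J\int_J\|q\|)$.

It remains to treat $\phi^\ext$. For $b\in D_j$ we have
$$|\dot X_b|\lesssim r_b^{-1},\qquad|\zeta_b-\zeta_j|=r_b^{3/2}|w_b|,\qquad|\dot\zeta_b-\dot\zeta_j|\lesssim r_b^{-1/2}|w_b|+|\dot w_b|.$$
By \eqref{extform}, the $\theta$-derivative of $\phi^\ext$ is thus related to its derivative along the trajectory by
$$\frac d{dt}\phi^\ext=r^{-2}\phi_\theta^\ext+O\big(r^2(L\|w\|+\|\dot w\|)\big),\qquad\phi^\ext=O(r^2\|w\|).$$
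An integration by parts gives $|\int_Jr^{-9/2}\phi^\ext_\theta g_a\,dt|\lesssim R_a^{-1/2}\|w\|_J|g_a|_J$. We conclude by integrating in $a$.
\end{proof}

\subsection{Proof of Proposition \ref{linear}}
The estimates are symmetric in time, so we assume $t\ge t'$. For an interval $J=[s,s+T]$, let $\bar q_J$ be the time average of $q$, and let $[f]_J^2=\frac1T\int_J\|f\|^2dt$. If $c_0$ is small, \eqref{L1} gives
$$\|w\|_J\lesssim\|w(s)\|+T[\dot w]_J\lesssim\|w(s)\|+T[q]_J.$$
In \eqref{L2}, we take $g(t)=\int_s^t(q-\bar q_J)$, for which $\|g\|_J\lesssim T[q-\bar q_J]_J$. The left-hand side equals $T[q-\bar q_J]_J^2$. Hence $[q-\bar q_J]_J\lesssim L\|w(s)\|+LT[q]_J$. Decreasing $c_0$ one last time, we obtain
\begin{equation}\label{osc}
[q-\bar q_J]_J+L\sup_J\|w\|\lesssim L\|w(s)\|+LT\|\bar q_J\|.
\end{equation}

We first pass from $q(t')$ to an average. Let $J_k=[t',t'+2^{-k}T]$, with $T=\min(T_0,t-t')$. By (A2) and \eqref{L1}, we have $\|\dot q\|\lesssim\eps^{-4}L(\|q\|+\|w\|)$. So $\|\bar q_{J_k}\|\lesssim\|q(t')\|+\|w(t')\|$ as soon as $2^{-k}\le\eps^5$, which happens for some $k=O(L)$. By \eqref{osc},
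$$\|\bar q_{J_k}-\bar q_{J_{k+1}}\|\lesssim L\|w(t')\|+c_02^{-k}\|\bar q_{J_k}\|.$$
Summing over these $O(L)$ values of $k$, we find $\|\bar q_{J_0}\|\lesssim\|q(t')\|+L^2\|w(t')\|$.

We then cover $[t',t]$ by $O(1+L|t-t'|)$ intervals of length $T$, starting from $J_0$, such that two consecutive ones overlap on at least half of their length. By \eqref{osc}, the quantity $L\|w(s)\|+\|\bar q_J\|$ is multiplied by at most a constant from one interval to the next. This proves the proposition. \qed

\subsection{Proof of Theorem \ref{stab}}
Let $\mathbf X(s)$ and $\tilde{\mathbf X}(s)$ be the positions of the labels in the two solutions. By Lemma \ref{lagr}, they are $C^1$ curves in the phase space of \eqref{approx}. They solve \eqref{approx} up to remainders $\mathbf E(s)$ and $\tilde{\mathbf E}(s)$. These remainders come from three sources: the smoothing of the kernel, the removal of the disks of radius $\eps$, and the difference $\tilde\omega^0-\omega^0$. The last two involve bounded vorticities of $L^1$ norm $O(\eps^2)$. By \eqref{Kf},
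\begin{equation}\label{rem}
\sup_a|\mathbf E_a(s)|+\sup_a|\tilde{\mathbf E}_a(s)|\lesssim\eps.
\end{equation}
For $t\le\min(\bar T,t_1)$, we differentiate $s\mapsto\Phi_{t-s}(\mathbf X(s))$. This gives the Alekseev-Gr\"obner formula \cite[Sect. I.14]{HNW}:
\begin{equation}\label{AG}
\mathbf X(t)-\Phi_t(\mathbf X(0))=\int_0^tD\Phi_{t-s}(\mathbf X(s))\,\mathbf E(s)\,ds.
\end{equation}

The remainder need not be small in the weighted norm of Proposition \ref{linear}, so we argue by duality. Let $\lambda=\eps^{1/18}$ and $E_i=\{i\}\cup\{a\in F:|a-z_i^0|<\lambda\}$. Let $\zeta^*$ be a family of vectors with $|\zeta_a^*|\le1$, which is constant on each $E_i$. At any admissible configuration, (A2) shows that the associated quantities satisfy $\|w\|+\|q\|\lesssim\lambda^{-7}$.

Let $\zeta^{(s)}=D\Phi_{t-s}(\mathbf X(s))^{-1}\zeta^*$. We use \eqref{sympl}, then \eqref{rem}, then Proposition \ref{linear} backward in time:
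$$\big|\sigma\big(D\Phi_{t-s}(\mathbf X(s))\mathbf E(s),\zeta^*\big)\big|=\big|\sigma(\mathbf E(s),\zeta^{(s)})\big|\lesssim\eps\,\|\zeta^{(s)}\|\lesssim\eps\,L\,e^{CLt}\lambda^{-7}.$$
This bounds the pairing of \eqref{AG} with $\zeta^*$. The same bound holds for $\tilde{\mathbf X}(t)-\Phi_t(\tilde{\mathbf X}(0))$. It also holds for $\Phi_t(\mathbf X(0))-\Phi_t(\tilde{\mathbf X}(0))$, as we see by differentiating along the segment between the two initial configurations, which has length at most $\eps^2$.

We take $t_*=\min(t_1,\frac1{4C})$. Since $e^{CLt}=\eps^{-Ct}$, we get for $t\le t_*$
$$\big|\sigma\big(\mathbf X(t)-\tilde{\mathbf X}(t),\zeta^*\big)\big|\lesssim\eps^{1/2}\lambda^{-7}=\eps^{1/9}.$$
Taking the supremum over $\zeta^*$, we find
$$\int_{F\setminus\bigcup E_i}|\mathbf X_a-\tilde{\mathbf X}_a|\,d|\mu|+\sum_i\Big|\int_{E_i}(\mathbf X_a-\tilde{\mathbf X}_a)\,d\mu\Big|\lesssim\eps^{1/9}.$$
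The fluid particles issued from the disks $|a-z_i^0|<\lambda$ stay at a bounded distance from $z_i^0$, and they carry a total absolute vorticity $O(\lambda^2)=O(\eps^{1/9})$. As $\gamma_i\ne0$, the estimate of Theorem \ref{stab} follows. This completes the proof of Theorems \ref{main} and \ref{main2}. \qed

\end{document}
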